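\documentclass{amsart}

\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Conv}[equation]{Convention}
\newtheorem{Rem}[equation]{Remark}

\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\coker}{coker}
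\newcommand{\can}{\mathrm{can}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title[Finite generation over ring spectra]{The Evens--Venkov theorem \\ for commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20J06, 55N20, 55P43, 55P91, 55T25}

\begin{abstract}
We prove that $R^*(BG)$ is Noetherian for every finite group $G$ and every commutative ring spectrum $R$ with Noetherian homotopy ring. This extends the Evens--Venkov theorem and, for finite groups, removes the complex orientation required in the version of Pol and Williamson. The result holds with twisted coefficients, and the associated homotopy fixed point spectral sequences degenerate at a finite page. Consequences include the orientability of a multiple of every representation, a spectral form of Noether's finiteness theorem, and the detection of projectivity by cohomological support. We also show that the theorem fails for $\bbE_2$-rings.
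\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns finiteness properties of the generalized cohomology of finite groups. By the theorem of Evens and Venkov \cite{Evens61,Venkov59}, which builds on work of Golod \cite{Golod59}, the cohomology ring of a finite group $G$ with coefficients in a Noetherian commutative ring is again Noetherian. The geometric approach to representation theory through support varieties rests on this fact. Our goal is to establish it over ring spectra.

Call a commutative ring spectrum $R$ \emph{Noetherian} if the graded ring $\pi_*R$ is Noetherian. The Atiyah--Hirzebruch spectral sequence
\[
H^s(G;\pi_tR) \Longrightarrow R^{s-t}(BG)
\]
then starts from a Noetherian ring. This alone says little about the abutment, since infinitely many non-zero differentials can destroy finite generation. We show that there are never infinitely many.

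\begin{Thm*}
If $R$ is a Noetherian commutative ring spectrum and $G$ is a finite group, then $R^*(BG)$ is a Noetherian ring.
\end{Thm*}

For particular theories, results of this kind go back to Atiyah \cite{Atiyah61} for $K$-theory and to Ravenel \cite{Ravenel82} for Morava $K$-theory; see also \cite{HKR00,GS99} for Lubin--Tate theory and its relatives and \cite{BG03,BG10} for connective $K$-theory. The most general earlier statement known to us is due to Pol and Williamson \cite[Thm.~4.4 and Cor.~4.5]{PW23}. They treat compact Lie groups, under the assumption that $R$ is complex orientable. That assumption supplies the Chern classes on which Venkov's argument depends. We assume no orientation, and no bound on connectivity or chromatic height.

\subsection{Overview of results}

An $R$-linear representation of $G$ is an object of $\Fun(BG,\Mod(R))$. We call it \emph{finite} if its homotopy groups form a finitely generated $\pi_*R$-module. In full, the main theorem (Theorem~\ref{thm:main}) reads as follows.

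\begin{thmx}\label{thm:a}
Let $R$ be a Noetherian commutative ring spectrum, $G$ a finite group, and $M$ a finite $R$-linear representation of $G$. The homotopy fixed point spectral sequence of $M$ degenerates at a finite page, and $\pi_*M^{hG}$ is a finitely generated module over the Noetherian ring $\pi_*R^{hG} = R^{-*}(BG)$.
\end{thmx}

Although we do not assume orientations, the proof produces some. A real representation $V$ of $G$ is \emph{$R$-orientable} if $R \otimes S^V$ is equivalent to $\Sigma^{\dim V}R$ with the trivial action. No positive multiple of the sign representation of $C_2$ is orientable over the sphere spectrum. In contrast, Theorem~\ref{thm:orient} states:

\begin{thmx}\label{thm:b}
For $R$ and $G$ as above, there is an integer $N \geq 1$ such that $V^{\oplus N}$ is $R$-orientable for every real representation $V$ of $G$.
\end{thmx}

Finite orientation orders and related periodicities are known for higher real $K$-theories, with explicit bounds \cite{BC22,DHLLSWX}. Theorem~\ref{thm:b} allows us to let the group act on the ring as well. The outcome (Theorem~\ref{thm:noether}) is a spectral version of Noether's finiteness theorem for invariants together with Evens' extension of it to cohomology.

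\begin{thmx}\label{thm:c}
Let $S$ be a Noetherian commutative ring spectrum and $R$ a commutative $S$-algebra such that $\pi_*R$ is a finitely generated $\pi_*S$-algebra. If a finite group $G$ acts on $R$ through $S$-algebra maps, then $R^{hG}$ is Noetherian and $\pi_*R$ is a finitely generated $\pi_*R^{hG}$-module.
\end{thmx}

In \S\ref{ssec:consequences} we deduce that the Tate construction $R^{tC_p}$ of a Noetherian commutative ring spectrum is Noetherian, as are all geometric fixed points of its Borel theory. We also show that cohomological support detects the thick tensor ideal generated by $R[G]$.

None of this follows from the multiplicative structure of the spectral sequence alone. Theorem~\ref{thm:example} shows that higher commutativity is needed:

\begin{thmx}\label{thm:d}
There is an $\bbE_2$-ring $R$ such that $\pi_*R$ is Noetherian but $R^*(BC_2)$ is not.
\end{thmx}

\subsection{Overview of methods}

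Theorem~\ref{thm:a} reduces to the claim that every class in $H^{2i}(G;\bbZ)$ has a power which is a permanent cycle. We prove this by dividing the homogeneous spectrum of $\pi_*R$ into two parts. Let $\fa$ be the ideal generated by the elements of positive degree.

Away from $V(\fa)$, the ring $R$ is locally periodic. Taking a tensor power of a periodicity equivalence $\Sigma^mR \simeq R$ orients $m$ times any permutation representation. This use of the multiplicative norm \cite{Evens63} is familiar from the work of Hill, Hopkins, and Ravenel \cite{HHR16}; see also \cite[Cor.~3.14]{BBHS20} and \cite[Lem.~2.3]{DHLLSWX}. The resulting Euler classes force the spectral sequence to degenerate at some page $r_0$ on each member of a finite open cover.

The local Thom classes need not agree on overlaps, and we do not try to glue them. Instead we descend the degeneration. From page $r_0$ onwards, every differential for $R$ takes values in $\fa$-torsion. Since $\pi_*R/\fa$ vanishes in positive degrees, this torsion lies below a fixed row, and later pages cannot create new torsion. A long differential leaving the zeroth row therefore has no possible target. The diagram summarizes the argument.
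\[
\xymatrix@C=4pc{
*+[F]{\txt{periodic rings\\ Proposition~\ref{prop:periodic}}} \ar[r]^-{\text{descent}} &
*+[F]{\txt{finite generation\\ Theorem~\ref{thm:main}}} \ar[d] \\
*+[F]{\txt{invariants\\ Theorem~\ref{thm:noether}}} &
*+[F]{\txt{orientability\\ Theorem~\ref{thm:orient}}} \ar[l]_-{\text{norms}}
}
\]

Our methods leave two cases undecided: compact Lie groups of positive dimension, and actions on $R$ which are not linear over a Noetherian base.

\subsection{Conventions and terminology}

We work with $\infty$-categories, and a commutative ring spectrum is an $\bbE_\infty$-ring. Ideals, submodules, and elements of graded objects are homogeneous, and the Noetherian condition refers to homogeneous submodules. The letter $G$ always denotes a finite group, which acts trivially unless stated otherwise. Real and complex representations are finite-dimensional. We write $S(V)$ for the unit sphere of $V$, $S^V$ for its one-point compactification, and $kV$ for $V^{\oplus k}$.

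\section{Degeneration and finite generation}\label{sec:prelim}

This section reduces finite generation to the existence of enough permanent cycles. The arguments are those of Evens \cite{Evens61}, Venkov \cite{Venkov59}, and Quillen \cite{Quillen71}, arranged for graded coefficients.

\subsection{The homotopy fixed point spectral sequence}

\begin{Rec}\label{rec:ss}
Let $M$ be a spectrum with $G$-action. Applying $(-)^{hG}$ to its Whitehead tower gives a spectral sequence
\[
E_2^{s,t}(G,M) = H^s(G;\pi_tM) \Longrightarrow \pi_{t-s}M^{hG}, \qquad d_r\colon E_r^{s,t} \to E_r^{s+r,t+r-1}.
\]
We call $E_r^{*,t}$ the $t$-th \emph{row}. For the trivial action this is the Atiyah--Hirzebruch spectral sequence of $BG$. A class \emph{survives to $E_r$} if $d_2,\ldots,d_{r-1}$ vanish on it, and it is a \emph{permanent cycle} if it survives to every page; its image on later pages may be zero. The spectral sequence \emph{degenerates at $E_{r_0}$} if $d_r=0$ for all $r \geq r_0$. We use three standard properties.
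\begin{enumerate}
\item[(a)] Equivariant pairings of spectra induce pairings of spectral sequences. These satisfy the Leibniz rule, are given by the cup product on $E_2$, and are compatible with the filtrations on the abutments; see \cite{Dugger03}.
\item[(b)] Restriction and transfer for a subgroup induce maps of spectral sequences, given on $E_2$ by restriction and corestriction.
\item[(c)] The spectral sequence converges conditionally. If it degenerates at a finite page, it converges strongly \cite[Thm.~7.1]{Boardman99}: in each degree, the filtration $\pi_*M^{hG} = F^0 \supseteq F^1 \supseteq \cdots$ is complete and Hausdorff, with associated graded $E_\infty$.
\end{enumerate}
\end{Rec}

If $R$ is a commutative ring spectrum with $G$-action, the unit maps $H^*(G;\bbZ)$ to the zeroth row of $E_2(G,R)$. We suppress this map from the notation.

\begin{Lem}\label{lem:powers}
If $c \in H^{2i}(G;\bbZ)$ and $r \geq 2$, then $c^{N}$ survives to $E_r(G,R)$ for $N = |G|^{r-2}$.
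\end{Lem}
\begin{proof}
Suppose a power $z$ of $c$ survives to $E_r$. It is central and of even degree, so $d_r(z^{|G|}) = |G|\,z^{|G|-1}d_r(z)$. This vanishes because $|G|$ annihilates $E_r^{s,t}$ for $s>0$. The claim follows by induction on $r$.
\end{proof}

\begin{Not}\label{not:chern}
Fix a faithful representation $G \to U(n)$ and write $c_j \in H^{2j}(G;\bbZ)$ for its Chern classes. For a graded ring $\Lambda$, let $\Lambda[c]$ be the bigraded polynomial ring on variables $c_1,\ldots,c_n$ in the zeroth row. It is a finite module over its subring $\Lambda[c^N] = \Lambda[c_1^N,\ldots,c_n^N]$.
\end{Not}

\begin{Prop}[Evens, Venkov]\label{prop:classical}
Let $\Lambda$ be a Noetherian graded-commutative ring and $Q$ a finitely generated $\Lambda$-module with a $\Lambda$-linear $G$-action. Then $H^*(G;Q)$ is a finitely generated $\Lambda[c]$-module.
\end{Prop}
\begin{proof}
The Serre spectral sequence of $U(n)/G \to BG \to BU(n)$, with local coefficients $Q$, consists of $\Lambda[c]$-modules and starts from $H^*(U(n)/G;Q)[c_1,\ldots,c_n]$. As $U(n)/G$ is a closed manifold, this is a Noetherian $\Lambda[c]$-module. Hence so is the $E_\infty$-page. The filtration is finite in each cohomological degree, so lifts of generators of $E_\infty$ generate the abutment.
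\end{proof}

\subsection{A criterion for finite generation}

\begin{Lem}\label{lem:acc}
Let $R$ be a commutative ring spectrum with $G$-action and $M$ an $R$-module in $\Fun(BG,\Sp)$. Let $P \to E_2(G,R)$ be a map of bigraded rings whose image consists of permanent cycles. If $E_2(G,M)$ is a Noetherian $P$-module, then $E_*(G,M)$ degenerates at a finite page and $E_\infty(G,M)$ is a Noetherian $P$-module.
\end{Lem}
\begin{proof}
All differentials are $P$-linear. The boundaries form an ascending chain of $P$-submodules of $E_2(G,M)$, which stabilizes, and from that point on the differentials vanish. The page $E_\infty$ is a subquotient of $E_2$.
\end{proof}

\begin{Lem}\label{lem:complete}
Let $B$ be a graded ring and $Q$ a graded $B$-module, equipped with multiplicative filtrations $F^0 \supseteq F^1 \supseteq \cdots$ which are complete and Hausdorff in each degree, with $F^0$ the whole object. Let $Q' \subseteq Q$ be a submodule, and suppose that the leading terms of $q_1,\ldots,q_k \in Q'$, of filtrations $s_1,\ldots,s_k$, generate $\gr Q'$ over $\gr B$. Then every element of $Q' \cap F^sQ$ has the form $\sum_l b_lq_l$ with $b_l \in F^{\max(s-s_l,0)}B$. In particular, if $\gr Q$ is Noetherian over $\gr B$, then $Q$ is Noetherian over $B$.
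\end{Lem}
\begin{proof}
Subtracting a combination of the stated form moves an element of $Q' \cap F^sQ$ into $Q' \cap F^{s+1}Q$. Repeat this step. The resulting series of coefficients converge in $B$, and the final remainder lies in $\bigcap_sF^sQ=0$.
\end{proof}

\begin{Prop}\label{prop:criterion}
Let $R$ be a commutative ring spectrum with $G$-action. Assume that
\begin{enumerate}
\item[(a)] $\pi_*R$ is a finite module over a Noetherian subring $\Lambda$ of the image of $\pi_*R^{hG}$;
\item[(b)] for some $N \geq 1$, the classes $c_1^N,\ldots,c_n^N$ are permanent cycles in $E_*(G,R)$.
\end{enumerate}
Let $M$ be an $R$-module in $\Fun(BG,\Sp)$ with $\pi_*M$ finitely generated over $\pi_*R$. Then $E_*(G,M)$ degenerates at a finite page, $E_\infty(G,M)$ is finitely generated over $\Lambda[c^N]$, and $\pi_*M^{hG}$ is a Noetherian $\pi_*R^{hG}$-module.
\end{Prop}
\begin{proof}
By Proposition~\ref{prop:classical}, $E_2(G,M)$ is a Noetherian module over $\Lambda[c^N]$, which acts through permanent cycles. Lemma~\ref{lem:acc} gives the first two claims, for $M$ as well as for $R$. Both spectral sequences therefore converge strongly, and $E_\infty(G,M)$ is Noetherian over $E_\infty(G,R)$. Now apply Lemma~\ref{lem:complete}.
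\end{proof}

\section{Periodic ring spectra}\label{sec:periodic}

In this section we prove degeneration when $\pi_*R$ contains a unit of positive degree. The permanent cycles will be Euler classes of representations, and the required Thom classes come from tensor powers of the unit.

\subsection{Orientations from periodicity}

Let $R$ be a commutative ring spectrum.

\begin{Def}
A virtual real representation $V$ of $G$ is \emph{$R$-orientable} if the invertible object $R \otimes S^{V-\dim V}$ of $\Fun(BG,\Mod(R))$ is equivalent to the unit $R$.
\end{Def}

The $R$-orientable virtual representations form a subgroup of $RO(G)$.

\begin{Lem}\label{lem:norm}
If $x \in \pi_mR$ is a unit with $m>0$, then $m\bbR[T]$ is $R$-orientable for every finite $G$-set $T$.
\end{Lem}
\begin{proof}
The symmetric monoidal structure on $\Mod(R)$ provides a functor
\[
(-)^{\otimes_R T}\colon \Mod(R) \longrightarrow \Fun(BG,\Mod(R)),
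\]
where $G$ permutes the factors. It sends $R$ to the unit and $\Sigma^mR$ to $R \otimes S^{m\bbR[T]}$. Applying it to the equivalence $x\colon \Sigma^mR \to R$ shows that $R \otimes S^{m\bbR[T]} \simeq R$. On the other hand, $x^{|T|}$ is an equivalence $\Sigma^{m|T|}R \simeq R$ of modules with trivial action.
\end{proof}

\begin{Lem}\label{lem:euler}
Let $V$ be a non-zero complex representation of real dimension $d$. If $V$ is $R$-orientable, then its Euler class $e(V) \in H^d(G;\bbZ)$ is a permanent cycle in $E_*(G,R)$.
\end{Lem}
\begin{proof}
An orientation gives an equivariant map $S^V \to \Sigma^dR$, hence a class in $\widetilde R^d(BG^V)$, where $BG^V = (S^V)_{hG}$ is the Thom space. Its restriction to the bottom cell is a unit of $\pi_0R$, which we may rescale to be $1$. The reduced Atiyah--Hirzebruch spectral sequence of $BG^V$ vanishes for $s<d$, and restriction to the bottom cell identifies $\widetilde H^d(BG^V;\pi_0R)$ with $\pi_0R$. Our class is thus detected by the image of the integral Thom class, which is consequently a permanent cycle. Pulling back along the zero section proves the claim.
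\end{proof}

\subsection{Degeneration in the periodic case}

For $p$-groups, differences of permutation representations already give enough Euler classes.

\begin{Lem}\label{lem:spheres}
A $p$-group $P$ has non-zero real representations $W_1,\ldots,W_l$, each a difference of two permutation representations in $RO(P)$, such that $P$ acts freely on $\prod_iS(kW_i)$ for every $k \geq 1$.
\end{Lem}
\begin{proof}
Choose normal subgroups $P = P_0 \supset P_1 \supset \cdots \supset P_l = 1$ of $P$ with successive quotients of order $p$, and let $W_i$ be the kernel of $\bbR[P/P_i] \to \bbR[P/P_{i-1}]$. An element $g \neq 1$ lies in $P_{i-1} \setminus P_i$ for some $i$, and then it generates $P_{i-1}/P_i$. The vectors of $\bbR[P/P_i]$ fixed by $g$ are those fixed by $P_{i-1}$, and these map isomorphically onto $\bbR[P/P_{i-1}]$. So $g$ has no fixed point on $S(kW_i)$.
\end{proof}

\begin{Prop}\label{prop:periodic}
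Let $R$ be a Noetherian commutative ring spectrum such that $A = \pi_*R$ has a unit of positive degree. Then $E_*(G,R)$ degenerates at a finite page.
\end{Prop}
\begin{proof}
For a Sylow subgroup $P \subseteq G$, restriction followed by transfer is multiplication by $[G:P]$ on $E_2(G,R)$, hence on every page. These indices have no common factor. Therefore $E_r(G,R)$ embeds into the sum of the $E_r(P,R)$ for every $r$, and we may assume that $G$ is a $p$-group.

Choose a unit of positive even degree $m$, and put $V_i = mW_i$ with $W_i$ as in Lemma~\ref{lem:spheres}. Each $V_i$ admits a complex structure and is $R$-orientable by Lemma~\ref{lem:norm}. By Lemma~\ref{lem:euler}, the classes $e_i = e(V_i)$ are permanent cycles. So are the elements of $A$, since the action is trivial. In view of Lemma~\ref{lem:acc}, it suffices to show that $H^*(G;A)$ is finitely generated over the polynomial ring $A[e] = A[e_1,\ldots,e_l]$.

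Let $X_j = \prod_{i \leq j}S(V_i)$ and $H_j = H^*((X_j)_{hG};A)$, so that $H_0 = H^*(G;A)$. The action on $X_l$ is free, so $H_l$ is the cohomology of a closed manifold and is finitely generated over $A$. The Gysin sequence embeds $H_{j-1}/e_jH_{j-1}$ into $H_j$. If $H_j$ is finitely generated over $A[e]$, then so is this quotient. As $e_j$ has positive cohomological degree, lifts of its generators generate $H_{j-1}$. Descending induction on $j$ finishes the proof.
\end{proof}

\section{Descent from the periodic locus}\label{sec:descent}

We now pass from the periodic localizations of $R$ to $R$ itself. The point is that modules supported on the complement of the periodic locus are bounded above.

\begin{Conv}\label{conv:main}
In this section, $R$ is a Noetherian commutative ring spectrum and $A = \pi_*R$. Let $\fa \subseteq A$ be the ideal generated by all elements of positive degree. Choose generators $x_1,\ldots,x_k$ of $\fa$ of positive degree and set $y_i = x_i^2$. The cases $\fa = 0$ and $\fa = A$ are allowed.
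\end{Conv}

\subsection{Bounding the torsion}

For an $A$-module $Q$, write $\Gamma Q$ for the submodule of elements annihilated by a power of $\fa$. Equivalently, $\Gamma Q$ is the kernel of $Q \to \prod_iQ[y_i^{-1}]$.

\begin{Lem}\label{lem:bounded}
For every $j \geq 1$, the ring $A/\fa^j$ vanishes in sufficiently large degrees.
\end{Lem}
\begin{proof}
The ring $A/\fa$ vanishes in positive degrees. If $D \geq 0$ bounds the degrees of the $x_i$, then $\fa^h/\fa^{h+1}$ is an $A/\fa$-module generated in degrees at most $hD$. It therefore vanishes in degrees above $hD$.
\end{proof}

For any $R$-linear representation $M$, the spectral sequence $E_*(G,M)$ consists of $A$-modules, with $A_t$ acting in bidegree $(0,t)$.

\begin{Lem}\label{lem:torsion}
For every $r \geq 2$ there is an integer $t_0$ such that $\Gamma E_r(G,R)$ is concentrated in the rows $t \leq t_0$.
\end{Lem}
\begin{proof}
By Lemma~\ref{lem:powers} we may choose $N$ so that all $c_j^N$ survive to $E_r$. Then $E_r(G,R)$ is a subquotient of the $A[c^N]$-module $E_2(G,R)$, which is Noetherian by Proposition~\ref{prop:classical}. Its submodule $\Gamma E_r(G,R)$ is thus a finitely generated module over $(A/\fa^j)[c^N]$ for some $j$. The classes $c_j$ lie in the zeroth row, so Lemma~\ref{lem:bounded} gives the claim.
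\end{proof}

A priori this bound depends on the page. The next result shows that it persists once the periodic localizations have degenerated.

\begin{Prop}\label{prop:descent}
Let $M$ be an $R$-linear representation of $G$, and let $r_0 \geq 2$ and $t_0$ be integers such that
\begin{enumerate}
\item[(a)] $E_*(G,M[y_i^{-1}])$ degenerates at $E_{r_0}$ for all $i$;
\item[(b)] $\Gamma E_{r_0}(G,M)$ is concentrated in the rows $t \leq t_0$.
\end{enumerate}
Put $r_1 = \max(r_0,t_0+2)$. Then every class in the zeroth row which survives to $E_{r_1}(G,M)$ is a permanent cycle.
\end{Prop}
\begin{proof}
Write $E_r = E_r(G,M)$. The cohomology of $G$ commutes with filtered colimits and localization is exact. Hence the natural map $E_r[y_i^{-1}] \to E_r(G,M[y_i^{-1}])$ is an isomorphism for $r=2$, and so for all $r$. By (a), the image $B$ of $d_r$ is contained in $\Gamma E_r$ whenever $r \geq r_0$.

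Let $Z$ be the kernel of $d_r$ for such an $r$. If $z \in Z$ becomes torsion in $Z/B$, then for each $i$ some $y_i^az$ lies in $B$ and is annihilated by a further power of $y_i$. So $z$ is itself torsion, and
\[
\Gamma E_{r+1} = (\Gamma Z)/B
\]
is a subquotient of $\Gamma E_r$. By (b) and induction, $\Gamma E_r$ is concentrated in the rows $t \leq t_0$ for all $r \geq r_0$, and so is the image of $d_r$.

Finally, $d_r$ maps the zeroth row to row $r-1$. If $r \geq r_1$, then $r-1>t_0$, so $d_r$ vanishes on the zeroth row.
\end{proof}

\subsection{The finite generation theorem}

\begin{Not}\label{not:constants}
Each $R[y_i^{-1}]$ is a Noetherian commutative ring spectrum with a unit of positive degree, or is zero. By Proposition~\ref{prop:periodic}, we may fix $r_0$ such that all the spectral sequences $E_*(G,R[y_i^{-1}])$ degenerate at $E_{r_0}$. Let $t_0$ be the bound of Lemma~\ref{lem:torsion} for this page, and put $r_1 = \max(r_0,t_0+2)$ and $N_1 = |G|^{r_1-2}$.
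\end{Not}

\begin{Thm}\label{thm:main}
Let $R$ be a Noetherian commutative ring spectrum and $G$ a finite group.
\begin{enumerate}
\item[(a)] For every $c \in H^{2i}(G;\bbZ)$, the class $c^{N_1}$ is a permanent cycle in $E_*(G,R)$.
\item[(b)] For every finite $R$-linear representation $M$, the spectral sequence $E_*(G,M)$ degenerates at a finite page and $\pi_*M^{hG}$ is a Noetherian $\pi_*R^{hG}$-module.
\end{enumerate}
In particular, $R^*(BG)$ is a Noetherian ring.
\end{Thm}
\begin{proof}
The class $c^{N_1}$ survives to $E_{r_1}$ by Lemma~\ref{lem:powers}. Proposition~\ref{prop:descent} for $M=R$ then gives (a). Part (b) follows from Proposition~\ref{prop:criterion} with $\Lambda = A$.
\end{proof}

\section{Orientability and further consequences}\label{sec:consequences}

The constants in Notation~\ref{not:constants} also control suitable twists of $R$ by representation spheres. This yields global Thom classes, from which the remaining finiteness statements follow.

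\subsection{Orientability}

We will use the following result of tom Dieck and Petrie \cite{tDP82}, in the form given in \cite[Thm.~0.1]{FLM01}. The kernel of the dimension function on the Picard group of genuine $G$-spectra is the Picard group of the Burnside ring, which is finite. Hence, if $V \in RO(G)$ satisfies $\dim V^H = 0$ for all subgroups $H$, then $S^{kV} \simeq S^0$ for some $k \geq 1$.

\begin{Thm}\label{thm:orient}
Let $R$ be a Noetherian commutative ring spectrum and $G$ a finite group. There is $N \geq 1$ such that $NV$ is $R$-orientable for all $V \in RO(G)$.
\end{Thm}
\begin{proof}
As $RO(G)$ is finitely generated, it suffices to show that each $V$ has an orientable positive multiple. We keep Convention~\ref{conv:main} and Notation~\ref{not:constants}.

First let $V = \bbR[T]$ be a permutation representation. Choose a positive even integer $m$ divisible by the degrees of all the $y_i$, and set $L = R \otimes S^{mV - m|T|}$. By Lemma~\ref{lem:norm}, we have $L[y_i^{-1}] \simeq R[y_i^{-1}]$ equivariantly. Thus every tensor power of $L$ satisfies condition (a) of Proposition~\ref{prop:descent} with the same $r_0$.

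Since $m$ is even, $G$ preserves the orientation of $mV$. This gives a class $u \in E_2^{0,0}(G,L)$ with
\[
\textstyle\bigoplus_{j \geq 0}E_2(G,L^{\otimes j}) \cong H^*(G;A)[u].
\]
The argument of Lemma~\ref{lem:powers} shows that $v = u^{N_1}$ survives to $E_{r_1}(G,M)$, where $M = L^{\otimes N_1}$. Multiplication by $v$ is an $A$-linear isomorphism $E_2(G,R) \to E_2(G,M)$ which commutes with $d_r$ for $r<r_1$. It therefore induces an isomorphism on $E_{r_0}$. So $M$ satisfies condition (b) with the same $t_0$, and $v$ is a permanent cycle by Proposition~\ref{prop:descent}.

The spectral sequence of $M$ converges strongly by Theorem~\ref{thm:main}. Hence $v$ detects an equivariant $R$-linear map $R \to M$. This map sends $1$ to a generator of $\pi_*M$, so it is an equivalence.

Now let $V$ be any real representation. Let $V'$ be the real representation underlying the sum of the Galois conjugates of $V \otimes \bbC$. Conjugation preserves the dimensions of fixed subspaces, so there is $a \geq 1$ with $\dim (V')^H = a\dim V^H$ for all $H$. By the result recalled above, a multiple of $V'-aV$ is orientable. The character of $V'$ is rational, so by Artin's induction theorem a multiple of $V'$ is a virtual permutation representation. The first case now shows that $V'$, and hence $V$, has an orientable multiple.
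\end{proof}

\begin{Rem}
The theorem fails for the sphere spectrum. If $\sigma$ is the sign representation of $C_2$, then $\mathrm{Sq}^N$ is non-zero on the mod $2$ Thom class of $N\sigma$, so this class does not come from stable cohomotopy.
\end{Rem}

\subsection{Homotopy invariants}

\begin{Thm}\label{thm:noether}
Let $S$ be a Noetherian commutative ring spectrum, and let $R$ be a commutative algebra in $\Fun(BG,\Mod(S))$ such that $\pi_*R$ is a finitely generated $\pi_*S$-algebra. Let $M$ be an $R$-module in this category with $\pi_*M$ finitely generated over $\pi_*R$. Then $E_*(G,M)$ degenerates at a finite page and $\pi_*M^{hG}$ is a Noetherian $\pi_*R^{hG}$-module. Moreover, $\pi_*R$ is finitely generated over $\pi_*R^{hG}$.
\end{Thm}
\begin{proof}
We verify the hypotheses of Proposition~\ref{prop:criterion}. Condition (b) follows from Theorem~\ref{thm:main} for $S$, by naturality.

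For (a), use Theorem~\ref{thm:orient} to choose an even $N$ such that $NV$ is $S$-orientable for every subgroup $H \subseteq G$ and every $V \in RO(H)$. Let $y \in \pi_dR$ with $d$ divisible by $N$. We claim that the elementary symmetric functions $\sigma_j(y)$ of the elements $gy$, for $g \in G$, lie in the image of $\pi_*R^{hG}$.

The tensor product $\bigotimes_{g \in G}R$, with the permutation action, is the free commutative ring spectrum with $G$-action on the underlying ring of $R$. The counit is an equivariant map $\bigotimes_{g \in G}R \to R$. Let $T \subseteq G$ be a subset with $j$ elements, and let $H$ be its stabilizer under left translation. We obtain an $H$-equivariant map
\[
\textstyle S^{d\bbR[T]} \xrightarrow{\ y^{\otimes T}\ } \bigotimes_{g \in T}R \longrightarrow \bigotimes_{g \in G}R \longrightarrow R
\]
with underlying class $\prod_{g \in T}gy$. Extend it $S$-linearly and precompose with an $S$-orientation of $d\bbR[T]$, rescaled to agree with the standard identification on underlying modules. This lifts $\prod_{g \in T}gy$ to $\pi_{dj}R^{hH}$. The transfer of the lift to $\pi_{dj}R^{hG}$ has as underlying class the sum of the corresponding products over the orbit of $T$. Summing over the orbits of $j$-element subsets gives $\sigma_j(y)$, as claimed.

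Let $z_1,\ldots,z_h$ generate $\pi_*R$ over $\pi_*S$, and let $\Lambda$ be the $\pi_*S$-subalgebra generated by the elements $\sigma_j(z_i^N)$. It is Noetherian and lies in the image of $\pi_*R^{hG}$. Each $z_i^N$ is a root of the monic polynomial $\prod_g(X-gz_i^N)$, whose coefficients lie in $\Lambda$. So $\pi_*R$ is a finite $\Lambda$-module. This proves (a) as well as the last assertion.
\end{proof}

\subsection{Borel cohomology and support}\label{ssec:consequences}

For the rest of this section, $R$ is a Noetherian commutative ring spectrum with trivial action.

\begin{Cor}\label{cor:borel}
The following statements hold.
\begin{enumerate}
\item[(a)] For every finite $G$-CW complex $X$, the $R^*(BG)$-module $R^*(X_{hG})$ is finitely generated. In particular, this applies to $R^*(BH)$ for $H \subseteq G$.
\item[(b)] If a discrete group $\Pi$ has a subgroup of finite index with finite classifying space, then $R^*(B\Pi)$ is Noetherian.
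\item[(c)] The geometric fixed points $\Phi^G\underline{R}$ of the Borel $G$-spectrum $\underline{R} = F(EG_+,R)$ are Noetherian. In particular, so is $R^{tC_p}$.
\end{enumerate}
\end{Cor}
\begin{proof}
For (a), apply Theorem~\ref{thm:main} to $M = R^X$. For (b), choose the subgroup $\Pi_0$ to be normal, and apply the theorem to $G = \Pi/\Pi_0$ and $M = R^{B\Pi_0}$. For (c), let $W$ be the reduced regular representation, so that $\Phi^G\underline{R}$ is the colimit of the spectra $(R \otimes S^{jW})^{hG}$. An orientation of $NW$ identifies this colimit with the localization of $R^{hG}$ at the Euler class of $NW$.
\end{proof}

Let $\rep(G,R) = \Fun(BG,\Perf(R))$. By Theorem~\ref{thm:main}, the graded morphisms between any two of its objects form a finitely generated module over the Noetherian ring $R^*(BG)$. Every object thus has a closed cohomological support in $\Spec^h R^*(BG)$, cut out by the annihilator of its identity map. Moreover, Balmer's comparison map $\Spc(\rep(G,R)) \to \Spec^hR^*(BG)$ is surjective, as this holds whenever the graded endomorphism ring of the unit is Noetherian \cite[Thm.~7.3]{Balmer10}. As in modular representation theory, support detects projectivity.

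\begin{Cor}\label{cor:projectivity}
Let $I$ be the kernel of $R^*(BG) \to R^*$. An object $M \in \rep(G,R)$ lies in the thick tensor ideal generated by $R[G]$ if and only if a power of $I$ annihilates $\mathrm{id}_M$.
\end{Cor}
\begin{proof}
A map out of $R[G]$ is determined by a non-equivariant homotopy class, so $I$ annihilates $\mathrm{id}_{R[G]}$. The objects whose identity is annihilated by a power of $I$ form a thick tensor ideal, which gives one implication.

Conversely, suppose that a power of $I$ annihilates $\mathrm{id}_M$. Choose $\zeta_j \in I$ of filtration $2jN_1$ representing $c_j^{N_1}$, and let $P$ be a Sylow subgroup. The representation in Notation~\ref{not:chern} is faithful on $P$, so $E_\infty(P,R)$ is finitely generated over $A[c^{N_1}]$, where $A = \pi_*R$. Apply Lemma~\ref{lem:complete} to $R^*(BP)$ as a module over the graded power series ring $A[[\zeta_1,\ldots,\zeta_n]]$. It shows that $F^sR^*(BP)$ lies in the ideal generated by the $\zeta_j$ for large $s$. Hence every element of $F^1R^*(BP)$ acts nilpotently on the restriction $M|_P$.

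Take $W_1,\ldots,W_l$ as in Lemma~\ref{lem:spheres} and $N$ as in Theorem~\ref{thm:orient} for $P$. The $R$-theoretic Euler classes of the $NW_i$ lie in $F^1R^*(BP)$, and their cones are shifts of $R \otimes S(NW_i)_+$. As they act nilpotently, $M|_P$ lies in the thick subcategory generated by $M|_P \otimes (\prod_iS(NW_i))_+$. The product of spheres is a finite free $P$-complex. Inducing up, we find that $M \otimes_R R[G/P]$ lies in the thick tensor ideal generated by $R[G]$.

The composite $R \to R[G/P] \to R$ has underlying degree $[G:P]$. An integral combination of these composites, over the Sylow subgroups, therefore has degree $1$ and is an equivalence. So $M$ is a retract of $\bigoplus_P M \otimes_R R[G/P]$.
\end{proof}

\section{A counterexample for $\bbE_2$-rings}\label{sec:example}

Section~\ref{sec:prelim} and the descent argument use little more than homotopy commutativity, whereas Lemma~\ref{lem:norm} uses the symmetric monoidal structure on $\Mod(R)$. We show that some such input is necessary, by equalizing two different $\bbF_2$-algebra structures.

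\begin{Rec}\label{rec:frobenius}
Let $K = \bbF_2^{tC_2}$, so that $\pi_*K = \bbF_2[x^{\pm1}]$ with $|x|=1$. There are two maps of commutative ring spectra $\can,\varphi\colon \bbF_2 \to K$, the canonical map and the Tate-valued Frobenius. With respect to the module structure given by $\can$, the map $\varphi$ is the total Steenrod square $\sum_{i \geq 0}x^i\mathrm{Sq}^i$ \cite[Thm.~IV.1.15]{NS18}.
\end{Rec}

Following Lurie \cite{Lurie15}, let $T$ be the Thom spectrum of the double loop map
\[
\bbZ \simeq \Omega^2BU(1) \longrightarrow \Omega^2BU \simeq \bbZ \times BU \longrightarrow \Pic(\bbS).
\]
It is an $\bbE_2$-ring with underlying spectrum $\bigoplus_{j \in \bbZ}S^{2j}$. The summand $S^2$ defines a unit $y \in \pi_2T$, and $K' = \bbF_2 \otimes T$ has homotopy ring $\bbF_2[y^{\pm1}]$.

\begin{Lem}\label{lem:e2map}
There is a map of $\bbE_2$-rings $\iota\colon T \to K$ with $\iota(y) = x^2$.
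\end{Lem}
\begin{proof}
The commutative ring spectrum $C = \bbF_2^{tS^1}$ is even and $2$-periodic, and it maps to $K$. The double delooping $BU(1) \to B^2\Pic(C)$ of the composite $\bbZ \to \Pic(\bbS) \to \Pic(C)$ is zero on $\pi_2$, because $\Sigma^2C \simeq C$. The higher homotopy groups of $B^2\Pic(C)$ lie in odd degrees, while $BU(1)$ has only even cells. So this map is null. It follows that $C \otimes T$ is equivalent to the group algebra $C[\bbZ]$ as an $\bbE_2$-algebra over $C$. The augmentation gives a map $T \to C \to K$, which sends $y$ to the only unit of degree $2$.
\end{proof}

For $\gamma \in \{\can,\varphi\}$, define a map of $\bbE_2$-rings
\[
\alpha_\gamma\colon K' = \bbF_2 \otimes T \xrightarrow{\ \gamma \otimes \iota\ } K \otimes K \longrightarrow K.
\]

\begin{Thm}\label{thm:example}
Let $R$ be the equalizer of $\alpha_\can$ and $\alpha_\varphi$ in $\bbE_2$-rings. Then $\pi_*R$ is Noetherian and $R^*(BC_2)$ is not.
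\end{Thm}
\begin{proof}
For a space $X$, write $\delta_X = \alpha_\varphi - \alpha_\can\colon \pi_*(K')^X \to \pi_*K^X$. The fiber sequence defining $R^X$ is one of $R^X$-modules, so there is an exact sequence of $\pi_*R^X$-modules
\begin{equation}\label{eq:equalizer}
0 \longrightarrow \Sigma^{-1}\coker\delta_X \longrightarrow \pi_*R^X \longrightarrow \ker\delta_X \longrightarrow 0.
\end{equation}
The action on the left term factors through the quotient ring $\ker\delta_X$.

If $X$ is a point, then $\delta_X=0$, as both maps send $y$ to $x^2$. The outer terms of \eqref{eq:equalizer} are then finitely generated over $\bbF_2[y^{\pm1}]$, so $\pi_*R$ is Noetherian.

Now let $X = BC_2$, with generator $b \in H^1(X;\bbF_2)$, and put $z = x\cdot\can(b)$. Then $\pi_jK^X = x^j\bbF_2[[z]]$. The map $\alpha_\can$ identifies $\pi_j(K')^X$ with the set of those $x^jf(z)$ for which all exponents occurring in $f$ are congruent to $j$ modulo $2$. By Recollection~\ref{rec:frobenius}, we have $x\cdot\varphi(b) = z+z^2$. The map $\alpha_\varphi$ is multiplicative and preserves the skeletal filtration, so
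\[
\delta_X\big(x^jf(z)\big) = x^j\big(f(z+z^2)-f(z)\big).
\]

The automorphism $z \mapsto z+z^2$ of $\bbF_2((z))$ has infinite order, since its $h$-th iterate is a polynomial of degree $2^h$. If it fixed a non-zero power series $f$ without constant term, it would be an automorphism of the finite extension $\bbF_2((z))/\bbF_2((f))$, which is impossible. Thus $\ker\delta_X = \bbF_2[y^{\pm1}]$.

In degree $0$, the image of $\delta_X$ is contained in $\bbF_2[[z^2]]$. So $\coker\delta_X$ is infinite-dimensional in that degree, and it cannot be finitely generated over $\bbF_2[y^{\pm1}]$. The left term of \eqref{eq:equalizer} is therefore an ideal of $R^*(BC_2)$ which is not finitely generated.
\end{proof}

\end{document}
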